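\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\rb}{\bar\rho}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Universal relaxation of exclusion processes on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{TASEP, exclusion process, queue, mixing time, spectral gap}

\begin{abstract}
For every irreducible finite-range exclusion process with nonzero drift on a ring of $N$ sites, at a density bounded away from $0$ and $1$, we show that the mixing time has order $N^{3/2}$ and that there is no cutoff. On this time scale the transition matrix is asymptotically that of the TASEP with the same drift, and the ratio of the two spectral gaps tends to one. The theorem covers a larger class of lattice gases, which need not be integrable, attractive or translation invariant. The proof combines an entropy estimate, a comparison based on queues, and analytic continuation in the rates.

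We end with a conjecture about the worst initial states.
\end{abstract}
\maketitle

\section{Introduction}
In an exclusion process on the ring $\Z/N\Z$, particles jump at random between the sites, and a jump is cancelled if its target is occupied. In the \emph{totally asymmetric simple exclusion process (TASEP)} every jump is one step to the right. With several types of particles, even the stationary distribution is intricate. Ferrari and Martin \cite{FM} described it by queues, and Aas and Sj\"ostrand \cite{AS} derived a product formula from that description. Here we use queues to study the dynamics, with one type of particle. We ask how the chain approaches equilibrium, and how much the answer depends on the jump rule.

The prediction, which goes back to van Beijeren, Kutner and Spohn \cite{BKS}, is that driven systems relax in time $N^{3/2}$ whatever their microscopic details. Bethe ansatz calculations give a spectral gap of order $N^{-3/2}$ for nearest-neighbour jumps \cite{GS,Kim,GM}. Schmid and Sly \cite{SS} proved that the TASEP mixes in time of order $N^{3/2}$. Height fluctuations on this time scale were found for the TASEP in \cite{BL,BLL}, and for nearest-neighbour jumps in both directions by Aggarwal, Corwin and Schmid \cite{ACS}.

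All these results depend on integrability. Other jump rules have been compared with the TASEP on the line. Sethuraman \cite{Se} and Quastel and Valk\'o \cite{QV} compared resolvents. The method of Quastel and Sarkar \cite{QS} gives height fluctuations for small perturbations of the TASEP; see \cite{DZ} for its scope. For the mixing time and the gap of a non-integrable process with drift, we know of no published bounds that improve on the diffusive time scale.

We prove the prediction for all finite-range exclusion processes with drift, and for many processes whose rates depend on the surrounding particles. Besides the exponent, the transition matrix and the slowest relaxation rates turn out to be universal.

Section~\ref{se:results} states the results, and Section~\ref{se:queues} introduces height functions and queues. The next two sections contain the two main lemmas. The first says that every initial state quickly acquires an essentially bounded density. The second says that functions of the macroscopic profile evolve as they do under the TASEP. They are combined in Section~\ref{se:proof}. The estimates that we need for the TASEP itself are derived from explicit formulas in Section~\ref{se:explicit}, and Section~\ref{se:open} lists what remains open.

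\section{Notation and results}\label{se:results}
Fix $\delta>0$. Let $\Omega\subset\{0,1\}^{\Z/N\Z}$ be the set of states with $k$ particles, where $\rho=k/N\in[\delta,1-\delta]$. Put
\[
\rb=1-\rho,\qquad \chi=\rho\rb,\qquad T=N^{3/2}.
\]
Let $\pi$ be the uniform distribution on $\Omega$. Inner products, norms and operator norms refer to $L^2(\pi)$ unless we say otherwise.

Let $A_z$ be the generator under which each particle tries to jump $z$ steps to the right at rate one. The TASEP is $L_0=A_1$, and we put $S=A_1+A_{-1}=L_0+L_0^*$. An \emph{edge} is a pair $e=(\eta,\eta')$ such that a TASEP jump takes $\eta$ to $\eta'$. We write $\nabla_ef=f(\eta')-f(\eta)$ and
\[
\cE(f)=-\ip f{Sf}=|\Omega|^{-1}\sum_e|\nabla_ef|^2.
\]
A real matrix is \emph{balanced on} an interval $I$ if it acts only on the occupation variables in $I$, conserves the number of particles, and has zero row and column sums.

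\begin{defi}
A \emph{driven gas} with drift $m>0$ and range $R$ is a Markov generator
\[
L=mL_0+B,\qquad B=\sum_{x\in\Z/N\Z}B_x,
\]
where $B_x$ is balanced on $I_x=\{x+1,\dots,x+R\}$ and has entries of modulus at most $R$, and where $-\ip f{Lf}\ge\cE(f)/R$ for all real $f$.
\end{defi}

Its stationary distribution is $\pi$. All limits are taken as $N\to\infty$ along an arbitrary sequence of gases with $m,R,\delta$ fixed, and $N$ is always assumed large. Positive constants $c,C$ may depend on these three parameters. Let
\[
d_L(t)=\max_\eta\|e^{tL}(\eta,\cdot)-\pi\|_\TV,
\]
and let $0=r_0(L)<r_1(L)\le r_2(L)\le\dotsb$ be the real parts of the eigenvalues of $-L$, with multiplicity. Thus $r_1$ is the spectral gap.

\begin{theo}\label{th:main}
Let $L$ be a driven gas with drift $m$.
\begin{enumerate}
\item[(a)] For all $t\ge0$ we have $\frac12e^{-Ct/T}\le d_L(t)\le Ce^{-ct/T}$.
\item[(b)] If $t=t_N$ satisfies $\liminf t/T>0$, then $\|e^{tL}-e^{mtL_0}\|\to0$ and
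\[
\sum_\eta\pi(\eta)\,\|e^{tL}(\eta,\cdot)-e^{mtL_0}(\eta,\cdot)\|_\TV\to0.
\]
\item[(c)] The gap has order $N^{-3/2}$, and $r_1(L)/r_1(L_0)\to m$. Moreover, $e^{-Tr_j(L)/m}-e^{-Tr_j(L_0)}\to0$ for every fixed $j$.
\end{enumerate}
\end{theo}

The proof is given in Section~\ref{se:proof}. The most familiar special case is the following.

\begin{coro}
Let $p\ge0$ be a function on $\Z$ whose support is finite and generates $\Z$, and suppose that $m=\sum_zzp(z)\ne0$. The exclusion process $\sum_zp(z)A_z$ has mixing time of order $N^{3/2}$, without cutoff, and its gap is asymptotic to $|m|\,r_1(L_0)$.
\end{coro}
\begin{proof}
By reflection we may assume that $m>0$. We decompose into cycles, as in \cite{Va}. Exclusion on an oriented cycle is balanced, since the patterns $10$ and $01$ occur equally often around it. For $z\ge1$, summing over the cycles $x\to x+z\to x+z-1\to\dots\to x$ gives $A_z+zA_{-1}$, and their mirror images give $A_{-z}+zA_1$. Hence $A_z-zA_1$ is a sum of balanced matrices for every $z\ne0$.

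Each transposition $(x,x+1)$ is a product of boundedly many nearby transpositions $(y,y+z)$ with $p(z)>0$, which gives $-\ip f{Lf}\ge c\,\cE(f)$. So the process is a driven gas. The two bounds in (a) exclude cutoff.
\end{proof}

For example, let the particles jump two steps right or one step left, each at rate one. No jump of this process is a TASEP jump. Yet from a typical state, its law at time $N^{3/2}$ is asymptotically indistinguishable from that of the TASEP. This remains true if we add any local exchanges that are reversible for $\pi$, with bounded rates that may depend on the position and on the neighbouring particles.

From now on we rescale time so that $m=1$, and we write $P_t=e^{tL}$. A \emph{fibre} of an interval is a maximal set of states that agree outside it. Fibres are connected by their edges. Since $B_x$ kills constants on both sides, every fibre $F$ of $I_x$ satisfies
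\begin{equation}\label{eq:fibre}
\Bigl|\sum_{\eta\in F}f(\eta)B_xg(\eta)\Bigr|\le C\,\osc_Ff\,\osc_Fg ,
\end{equation}
where $\osc$ denotes oscillation. Summation gives the sector inequality
\begin{equation}\label{eq:sector}
|\ip f{Bg}|\le C\sqrt{\cE(f)\cE(g)}.
\end{equation}

\section{Heights and queues}\label{se:queues}
\subsection{Heights}
A \emph{height function} of $\eta$ is a map $h:\Z\to\Z$ with $h(x-1)-h(x)=\eta(x)$. Its tilted version $\tilde h(x)=h(x)+\rho x$ is periodic. The set $\X$ of all height functions is a distributive lattice under the pointwise order. A jump from $x$ to $x+1$ raises $h$ by one on $x+N\Z$, turning a \emph{valley} into a \emph{peak}. In this way edges, fibres and all our operators lift to $\X$. We give each point of $\X$ the mass $N^{-1/2}|\Omega|^{-1}$.

For $\nu\ge0$, put $L_\nu=L_0+\nu S$ and $P^\nu_t=e^{tL_\nu}$. Peaks and valleys are equally many, so $P^\nu_t$ is doubly stochastic on $\X$. When two copies of this process, or of its adjoint, are run with the same clocks, their order is preserved. Neither $\|h-h'\|_\infty$ nor the number of sites where the two states differ can increase.

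\begin{defi}
A sequence of functions $g_N$ on $\Omega$ is \emph{macroscopic} if for each $\varepsilon>0$ there is a $K$ with the following property. For large $N$ we have $\|g_N-G\|\le\varepsilon$ for some $G$ with $|G|\le K$ and
\[
|G(\eta)-G(\eta')|\le KN^{-1/2}\|h-h'\|_\infty
\]
whenever $h,h'$ are height functions of $\eta,\eta'$.
\end{defi}

We need five facts about the TASEP. The last is the theorem of Schmid and Sly \cite{SS}, and the others are proved in Section~\ref{se:explicit}.

\begin{prop}\label{pr:tasep}\leavevmode
\begin{enumerate}
\item[(a)] For the stationary TASEP and $t\le T$, the variables $N^{-1/2}\max_x|\tilde h_t(x)-h_0(0)-\chi t|$ are tight.
\item[(b)] Let $M\le2N^{1/47}$ be a sufficiently large integer, and let $\mu\le e^{M^{47}}\pi$ be a probability measure. For all $A\subset\Omega$,
\[
\mu P^0_{T/M^3}(A)\le e^{CM^{45}}\pi(A)+e^{-cM^{47}}.
\]
\item[(c)] If $|g_N|\le1$, $t\le T$ and $\liminf t/T>0$, then $P^0_tg_N$ is macroscopic.
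\item[(d)] $r_1(L_0)\le C/T$.
\item[(e)] $d_{L_0}(CT)\le1/4$.
\end{enumerate}
\end{prop}

\subsection{Queues}
Let $q=\nu/(1+\nu)$. For $h,\gamma\in\X$, put $d=h-\gamma$ and
\[
W_\nu(h,\gamma)=\prod_{\substack{x\in\Z/N\Z\\ d(x)>d(x+1)}}\bigl(1-q^{d(x)}\bigr)\quad\text{if }d\ge0,
\]
and let $W_\nu(h,\gamma)=0$ otherwise. One may think of $d$ as the length of a cyclic queue in which a service succeeds with probability $1-q^d$. Such queues are due to Martin \cite{Ma}, and $q=0$ gives those of \cite{FM}. Part (a) of the next lemma is a self-duality of the kind studied in \cite{CFG}.

A probability mass function $\phi$ on $\X$ is \emph{$K$-gentle} if its projection to $\Omega$ is at most $K\pi$ and
\[
\phi(\gamma)\le\phi(\gamma')\exp\bigl(KN^{-1/2}\|\gamma-\gamma'\|_\infty\bigr)\quad\text{for all }\gamma,\gamma'.
\]
By the coupling above, $P^\nu_t$ and its adjoint preserve this property.

\begin{lemma}\label{lm:queue}
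\textup{(a)} The matrix $W_\nu$ commutes with $L_\nu$.

Now fix $\nu>0$ and $K$. Let $\phi,\psi$ be $K$-gentle, and put $g=W_\nu\phi$ and $v=W_0^*\psi$, so that $v(h)=\sum_{\gamma\ge h}\psi(\gamma)$.

\textup{(b)} If $e,e'$ are edges in the same fibre of an interval of length at most $R+2$, then $0\le\nabla_{e'}g\le C\nabla_eg$. Here $C$ depends only on $\nu$ and $R$.

\textup{(c)} With the inner product of $\X$, we have $\ip v{Sg}=O(N^{-5/2})$.
\end{lemma}
\begin{proof}
Suppose that $h$ and $\gamma$ have valleys at $x$, let $h^+,\gamma^+$ be the results of raising them, and put $n=d(x)$. The block of $W_\nu$ with rows $h,h^+$ and columns $\gamma,\gamma^+$ vanishes if $n<0$. Otherwise it is $W_\nu(h,\gamma)w$, where
\[
w=\begin{pmatrix}1&1-q^n\\1-q^{n+1}&1\end{pmatrix},\qquad
\begin{pmatrix}-1&1\\q&-q\end{pmatrix}w=w\begin{pmatrix}-q&1\\q&-1\end{pmatrix},
\]
with $0^0=1$. If only one of two paths has a corner at $x$, flipping it does not change $W_\nu$. Summed over $x$, the two matrices multiplying $w$ both give $L_\nu/(1+\nu)$, because peaks and valleys are equally many. This proves (a).

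For $e=(h,h^+)$, the same block gives
\begin{equation}\label{eq:grad}
\nabla_eg=\sum_{\gamma\text{ with a valley at }x}W_\nu(h,\gamma)\,q^{h(x)-\gamma(x)}\bigl(\phi(\gamma^+)-q\phi(\gamma)\bigr).
\end{equation}
The last factor is $(1-q+o(1))\phi(\gamma)$. Let $\gamma'$ index a nonzero term of the corresponding sum for $e'$, whose lower end we call $h'$. Rearrange the particles of $\gamma'$ inside the interval to make a valley at $x$, and then lower the path by $2(R+2)$. The resulting $\gamma$ satisfies $0\le(h-\gamma)-(h'-\gamma')\le C$. The factors of $W_\nu$ outside the interval have not decreased, and those inside are at least $1-q$. So the term of $\gamma$ is at least a constant times that of $\gamma'$. Each $\gamma$ arises boundedly often, and (b) follows.

For (c), note that $|\nabla_ev|$ is the $\psi$-mass of the paths $\gamma'\ge h$ that touch $h$ at $x$. Together with \eqref{eq:grad} this gives
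\[
|\ip v{Sg}|\le CK^2N^{1/2}\sum_{n\ge0}q^np_n .
\]
Here $p_n$ is the probability that three independent uniform paths satisfy $\gamma\le h\le\gamma'$, when they are placed with gaps $n$ and $0$ at the origin.

Let $\Theta$ be the characteristic function of $\mathrm{Bin}(N,\rho)-k$, so that $|\Theta(\theta)|\le e^{-cN\theta^2}$ on $[-\pi,\pi]$. Put $(x_1,x_2,x_3)=(0,n+1,n+2)$. The Lindstr\"om--Gessel--Viennot formula and Fourier inversion give
\[
p_n\le CN^{3/2}\int_{[-\pi,\pi]^3}\bigl|\det(e^{\mathrm ix_i\theta_j})\bigr|^2\prod_j|\Theta(\theta_j)|\,d\theta .
\]
The determinant is antisymmetric in $\theta$, so it is $O((n+1)^3|\theta|^3)$. Hence $p_n\le C(n+1)^6N^{-3}$.
\end{proof}

\section{The first lemma}
\begin{lemma}\label{lm:first}
For each $\varepsilon>0$ there is a $K$ such that, for $t\ge\varepsilon T$, we can write $P_t=G+E$ with nonnegative matrices $G$ and $E$, where the entries of $G$ are at most $K/|\Omega|$ and the row sums of $E$ are at most $\varepsilon$.
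\end{lemma}

The idea is that a gas which produces little entropy can be imitated by the TASEP, and the TASEP does not stay in small sets. Call $\varphi$ on $\Omega$ \emph{Lipschitz} if moving one particle, over any distance, changes it by at most $1$. Let $f_t$ be the density of the gas with respect to $\pi$. The usual entropy production inequality gives
\begin{equation}\label{eq:entropy}
\int_0^\infty\cE(\sqrt{f_t})\,dt\le C\ip{f_0}{\log f_0}.
\end{equation}

\begin{lemma}\label{lm:imitate}
If $\varphi$ is Lipschitz, then
\[
\ip{f_\tau}\varphi\le\log\ip{f_0}{P^0_\tau e^\varphi}+C\int_0^\tau\cE(\sqrt{f_s})\,ds .
\]
\end{lemma}
\begin{proof}
By coupling, $\varphi_s=\log P^0_{\tau-s}e^\varphi$ is Lipschitz. Since $e^y-1-y\ge y^2/3$ for $|y|\le1$,
\[
\frac d{ds}\ip{f_s}{\varphi_s}\le\ip{f_s}{B\varphi_s}-\frac1{3|\Omega|}\sum_{e=(\eta,\eta')}f_s(\eta)(\nabla_e\varphi_s)^2 .
\]
On a fibre of $I_x$ we have $\osc\varphi_s\le R$ and $\osc f=2\sqrt{\min f}\,\osc\sqrt f+(\osc\sqrt f)^2$. So for any $\alpha>0$,
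\[
\osc f_s\,\osc\varphi_s\le\alpha(\min f_s)(\osc\varphi_s)^2+C_\alpha(\osc\sqrt{f_s})^2 .
\]
Insert this in \eqref{eq:fibre}. For small $\alpha$ the first terms are absorbed by the negative sum, so the derivative is at most $C\cE(\sqrt{f_s})$. Now integrate and use Jensen's inequality.
\end{proof}

The next lemma provides enough Lipschitz functions when the entropy is small.

\begin{lemma}\label{lm:smooth}
There is a doubly stochastic matrix $Q$ such that, for every set $A$ and every probability density $f$, the function $cN^{0.05}Q\one_A$ is Lipschitz and
\[
|\ip f{Q\one_A-\one_A}|\le CN^{0.7}\cE(\sqrt f)^{1/2}.
\]
\end{lemma}
\begin{proof}
Divide the ring into blocks of length between $N^{0.7}$ and $2N^{0.7}$. Let $Q$ first shuffle the contents of a uniformly random set $J$ of $\lfloor N^{0.4}\rfloor$ sites, and then shuffle each block.

Given $J$, each of these two steps is a conditional expectation $\mathsf E$, and $\|f-\mathsf Ef\|_1\le4\|\sqrt f-\mathsf E\sqrt f\|$. Let $g^{xy}$ be $g$ with the sites $x,y$ exchanged. The spectral gap of the Bernoulli--Laplace model \cite{DS} bounds the mean variance of $g$ under a shuffle of $J$ by $C|J|^{-1}\sum_{x,y\in J}\|g^{xy}-g\|^2$, and likewise for each block. Also, $\|g^{xy}-g\|^2$ is at most $C|x-y|$ times the part of $\cE(g)$ coming from the bonds between $x$ and $y$. So both steps satisfy $\|g-\mathsf Eg\|^2\le CN^{1.4}\cE(g)$, which proves the inequality.

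Now let two states differ by moving a particle from $x$ to $y$. The final law depends only on the block counts after the first step, so we may assume that $x,y$ lie in different blocks. With probability $1-O(N^{-0.6})$, the set $J$ avoids $x$ and $y$, it has order $N^{0.1}$ sites in each of the two blocks, and these sites together receive a proportion of particles in $[\delta/2,1-\delta/2]$. Given their total, the number going to the block of $x$ is hypergeometric with variance of order $N^{0.1}$. A shift by one compensates for the moved particle, and it costs $O(N^{-0.05})$ in total variation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:first}]
Let $M$ be as in Proposition~\ref{pr:tasep}(b), and suppose that $f_0\le e^{M^{47}}$. We claim that at time $T/M$ the law is within $C/M$, in total variation, of a law with density at most $e^{(M/2)^{47}}$. Upper bounds on densities persist in time, so it is enough to show this at some earlier time.

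Put $\tau=T/M^3$. By \eqref{eq:entropy} and averaging, some $t\in[T/2M,T/M]$ satisfies
\[
\cE(\sqrt{f_t})\le CM^{48}/T,\qquad\int_{t-\tau}^t\cE(\sqrt{f_s})\,ds\le CM^{45}.
\]
Let $A$ be the set where $f_t>\frac12e^{(M/2)^{47}}$, so that $\pi(A)\le e^{-cM^{47}}$. Let $D(\eta)$ be the number of particles that must be moved to bring $\eta$ into $A$, and put
\[
\varphi=\begin{cases}(M^{46}-D)_+&\text{if }M\ge\log^2N,\\
M^{46}(Q\one_A-1/M)_+&\text{otherwise.}\end{cases}
\]
In both cases $\varphi$ is Lipschitz, $0\le\varphi\le M^{46}$, and
\[
\ip{f_t}\varphi\ge M^{46}\bigl(\ip{f_t}{\one_A}-2/M\bigr).
\]
The support of $\varphi$ has measure at most $N^{2M^{46}}\pi(A)$ in the first case and $M\pi(A)$ in the second. Both bounds are at most $e^{-cM^{47}}$. Proposition~\ref{pr:tasep}(b) therefore gives $\ip{f_{t-\tau}}{P^0_\tau e^\varphi}\le2$, and Lemma~\ref{lm:imitate} gives $\ip{f_t}\varphi\le CM^{45}$. So $\ip{f_t}{\one_A}\le C/M$, and conditioning on the complement of $A$ proves the claim.

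Every initial density is at most $2^N$. Apply the claim to decreasing powers of two, from the one in $[N^{1/47},2N^{1/47})$ down to a large constant $M_0$. The total time is at most $2T/M_0$ and the total error is at most $C/M_0$.
\end{proof}

\section{The second lemma}
\begin{lemma}\label{lm:second}
If $g_N$ is macroscopic and $t\le T$, then $\|(P_t-P^0_t)g_N\|\to0$.
\end{lemma}

We first prove this for an open set of auxiliary gases that preserve the order on $\X$, by squeezing each of them between two nearest-neighbour processes. The use of Duhamel's formula with randomized barriers comes from \cite{QS}, and the squeezing is in the spirit of Aizenman and Grimmett \cite{AG}.

Let $J_x$ be $I_x$ with one more site at each end. Let $S_I$ be the part of $S$ acting inside $I$, and put
\[
V=\sum_x\bigl(e^{S_{I_x}}+e^{S_{J_x}}-2\bigr),\qquad L(\theta)=L_0+\theta_0S+\theta_1B+\theta_2V .
\]
The terms of $V$ are balanced, so \eqref{eq:fibre} and \eqref{eq:sector} hold for $V$ too. For a small constant $c_0$, call $\theta\in\mathbb R^3$ \emph{admissible} if
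\[
|\theta_0-2|<c_0,\qquad0<\theta_2<c_0,\qquad|\theta_1|<c_0\theta_2 .
\]

\begin{lemma}\label{lm:monotone}
For admissible $\theta$, the matrix $e^{tL(\theta)}$ is doubly stochastic. Both it and its adjoint preserve bounded increasing functions on $\X$.
\end{lemma}
\begin{proof}
The entries of $e^{S_{I_x}}$ within a fibre are at least $c$. So $\theta_1B_x+\theta_2e^{S_{I_x}}$ is nonnegative, which gives the first statement. Since $L_{\theta_0}$ preserves order, it remains to show that
\[
\nabla_e\bigl(\theta_1B_x+\theta_2e^{S_{I_x}}+\theta_2e^{S_{J_x}}\bigr)g\ge0
\]
for every edge $e$ and every increasing $g$. The last two terms are nonnegative. If the two sites of $e$ lie outside $I_x$, then the jump commutes with the nonnegative matrix above, and we are done.

Otherwise $e$ lies in a fibre $F$ of $J_x$, and $|\nabla_eB_xg|\le C\osc_Fg$. Run $S_{J_x}$ from both ends of $e$ with the same clocks. Each of the two discrepancies can trade places with any adjacent common particle or hole. So at time one the pair equals any prescribed edge of $F$ with probability at least $c$. Hence $\nabla_ee^{S_{J_x}}g\ge c\osc_Fg$, which suffices. The same argument applies to the adjoint.
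\end{proof}

\begin{lemma}\label{lm:squeeze}
Fix an admissible $\theta$ and let $t\le T$. On $\X$, put
\[
\Delta(v,g)=\ip v{(e^{tL(\theta)}-P^0_t)g}.
\]
Then $\Delta(\one_D,\one_U)\to0$, uniformly over down-sets $D$ and up-sets $U$ other than $\emptyset$ and $\X$.
\end{lemma}
\begin{proof}
Fix $K$, and let $\phi,\psi$ be $K$-gentle. Put $v=W_0^*\psi$ and $g^\nu=W_\nu\phi$ for $\nu\in\{1,3\}$. By parts (a) and (c) of Lemma~\ref{lm:queue},
\[
\ip v{(P^\nu_t-P^0_t)g^\nu}=\nu\int_0^t\ip{(P^0_s)^*v}{SP^\nu_{t-s}g^\nu}\,ds=O(1/N).
\]
Next, put $v_s=(e^{sL(\theta)})^*v$ and $g_s=P^\nu_{t-s}g^\nu$. Then
\[
\ip v{(e^{tL(\theta)}-P^\nu_t)g^\nu}=\int_0^t\ip{v_s}{((\theta_0-\nu)S+\theta_1B+\theta_2V)g_s}\,ds .
\]
Here $v_s$ is decreasing and $g_s$ is increasing, so $\ip{v_s}{Sg_s}$ is the normalized sum of $|\nabla_ev_s||\nabla_eg_s|$ over all edges. By \eqref{eq:fibre} and Lemma~\ref{lm:queue}(b),
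\[
|\ip{v_s}{Bg_s}|+|\ip{v_s}{Vg_s}|\le C\ip{v_s}{Sg_s},
\]
with $C$ independent of $K$. If $c_0$ is small, the integrand thus has the sign of $2-\nu$. We conclude that
\begin{equation}\label{eq:squeeze}
\Delta(v,g^1)\ge-O(1/N),\qquad\Delta(v,g^3)\le O(1/N).
\end{equation}

The rest is approximation. For functions with values in $[0,1]$, a change of $\varepsilon$ in $L^1(\X)$ in either argument changes $\Delta$ by at most $2\varepsilon$. Call $\gamma$ \emph{$A$-regular} if $\gamma(x)=\lfloor\sqrt Nf(x/N)-\rho x\rfloor$ for an $A$-Lipschitz function $f$ of period one. By Donsker's theorem for bridges, the ball of radius $\varepsilon\sqrt N$ around such a path has mass at least $c(A,\varepsilon)>0$. The ball of radius $r\sqrt N$ has mass at most $2r+1$. So for large $\lambda=\lambda(A,\varepsilon)$, the distribution
\[
\phi(\gamma')\propto\exp\bigl(-\lambda N^{-1/2}\|\gamma'-\gamma\|_\infty\bigr)
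\]
is $K(A,\varepsilon)$-gentle and has mean distance at most $\varepsilon\sqrt N$ from $\gamma$.

For $h\ge\gamma'$ we have $1\ge W_\nu(h,\gamma')\ge1-Nq^{\min(h-\gamma')}$. Hence $g^1$ and $g^3$ are both within $2\varepsilon$ of $\one\{h\ge\gamma\}$ in $L^1$. Similarly, $v$ can be made close to $\one\{h\le\beta\}$ for any $A$-regular $\beta$. So \eqref{eq:squeeze} proves the lemma for these two sets, uniformly for fixed $A$.

Finally, given $\varepsilon$, there are constants $A,r$ and $A$-regular paths $\gamma_1,\dots,\gamma_r$ such that $\mathbb E\min_i\|h-\gamma_i\|_\infty\le\varepsilon\sqrt N$ for a uniform $h$ with $h(0)=0$. Replace each $\gamma_i$ by its lowest vertical translate in $U$. Then $\bigcup_i\{h\ge\gamma_i\}$ is a subset of $U$ that misses mass at most $2\varepsilon$. Maxima of $A$-regular paths are $A$-regular, so inclusion--exclusion reduces this union to the previous case. Down-sets are treated in the same way.
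\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:second}]
Fix an admissible $\theta$. For an up-set $U$ as above, put $u=e^{tL(\theta)}\one_U$ and $u^0=P^0_t\one_U$. The functions $1-u$ and $1-u^0$ are averages of indicators of down-sets. So in $L^2(\X)$, uniformly in $U$,
\begin{equation}\label{eq:strong}
\|u-u^0\|^2=\Delta(1-u^0,\one_U)-\Delta(1-u,\one_U)\to0 .
\end{equation}

Let $G$ be as in the definition of a macroscopic sequence. Adding a constant, we may assume that $G\ge0$. Lift it to $g=G\cdot\one\{0\le h(0)<\sqrt N\}$. By Donsker's theorem, $g$ can be approximated in $L^2(\X)$ by bounded combinations of boundedly many indicators of boxes $\{a_i\le h(x_i)<b_i\text{ for }i\le r\}$. Each box is a signed sum of $2^r$ up-sets. So \eqref{eq:strong} gives $(e^{tL(\theta)}-P^0_t)g\to0$ in $L^2(\X)$.

The two functions here are nonnegative and have the same integral. By Proposition~\ref{pr:tasep}(a), almost all of the integral of $P^0_tg$ comes from a set of bounded mass. Hence the convergence holds in $L^1(\X)$. Summing over vertical translates, we get $(e^{tL(\theta)}-P^0_t)G\to0$ in $L^1(\pi)$, and then in $L^2(\pi)$ by boundedness. The same follows for $g_N$.

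Now take any unit vectors $f_N\in L^2(\pi)$ and consider the entire functions
\[
\Psi_N(\theta)=\ip{f_N}{(e^{tL(\theta)}-P^0_t)g_N},\qquad\theta\in\mathbb C^3 .
\]
On the segment from $(2,0,0)$ to $(0,1,0)$ we have $\re\ip f{L(\theta)f}\le-c\,\cE(f)$ for all complex $f$. By \eqref{eq:sector}, the left side is nonpositive on a convex complex neighbourhood of the segment that does not depend on $N$. There $e^{tL(\theta)}$ is a contraction, so the $\Psi_N$ are uniformly bounded. They tend to zero at the admissible points of the neighbourhood, which form a nonempty open subset of $\mathbb R^3$. By Vitali's theorem they tend to zero throughout it. In particular they do so at $(0,1,0)$, where $L(\theta)=L$.
\end{proof}

\section{Finishing the proof}\label{se:proof}
\begin{proof}[Proof of Theorem~\ref{th:main}]
In Lemma~\ref{lm:first}, which also applies to $L_0$, the Schur test gives $\|E\|\le\sqrt\varepsilon$. The matrix $G$ has Hilbert--Schmidt norm at most $K$, and it maps unit vectors to functions bounded by $K$.

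Let $s,\tau\le T$ with $\liminf\tau/T>0$. By these remarks and Proposition~\ref{pr:tasep}(c), $P^0_\tau=P^0_{\tau/2}(G+E)$ maps every sequence of unit vectors to a macroscopic one. Apply Lemma~\ref{lm:second} to $L$ and to the mirror image of $L^*$, which is also a driven gas. This gives
\begin{equation}\label{eq:sides}
\|(P_s-P^0_s)P^0_\tau\|\to0,\qquad\|P^0_\tau(P_s-P^0_s)\|\to0 .
\end{equation}
Next, for real $g$ put $u_s=(P_s-P^0_s)g$. By \eqref{eq:sector},
\[
\frac d{ds}\|u_s\|^2=-\cE(u_s)+2\ip{u_s}{BP_sg}\le C\cE(P_sg)\le-C\frac d{ds}\|P_sg\|^2,
\]
and therefore
\begin{equation}\label{eq:energy}
\|(P_\tau-P^0_\tau)g\|^2\le C\bigl(\|g\|^2-\|P_\tau g\|^2\bigr).
\end{equation}

Let $t\le T$ be as in (b), fix an integer $n$, and put $\tau=t/n$. For a unit vector $g$, some $j<n$ satisfies $\|P_{j\tau}g\|^2-\|P_{(j+1)\tau}g\|^2\le1/n$. By \eqref{eq:energy}, $P_tg$ is then within $C/\sqrt n$ of $P_{t-(j+1)\tau}P^0_\tau P_{j\tau}g$. By \eqref{eq:sides}, this is $P^0_tg+o(1)$. Since $n$ is arbitrary, $\|P_t-P^0_t\|\to0$. The semigroup property extends this to bounded $t/T$.

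Let $\Pi$ be the projection onto constants. The Schur test gives $\|P^0_t-\Pi\|\le2\sqrt{d_{L_0}(t)}$. By Proposition~\ref{pr:tasep}(e), for each $\varepsilon$ there is thus an $a$ such that $P_t$ and $P^0_t$ are within $\varepsilon$ of $\Pi$ at $t=aT$, and hence at all later times. This completes the first half of (b). Together with Lemma~\ref{lm:first} it also gives $d_L(CT)\le1/4$, and submultiplicativity gives the upper bound in (a).

For the second half of (b), put $Z=P_{t/2}-P^0_{t/2}$, so that $P_t-P^0_t=P_{t/2}Z+ZP^0_{t/2}$. Split $P_{t/2}$ and $P^0_{t/2}$ by Lemma~\ref{lm:first}. The terms containing $E$ have absolute row sums at most $2\varepsilon$. Those containing $G$ have Hilbert--Schmidt norm at most $K\|Z\|\to0$, and this norm bounds the average absolute row sum.

We turn to (c). The $j$th singular value of $P^0_T$ is at most $K/\sqrt j+\sqrt\varepsilon$. Choose an orthonormal basis such that, for each $j$, the span of its first $2j$ vectors contains the first $j$ left and right singular vectors. In these bases the $P^0_T$ form a norm-precompact sequence of operators on $\ell^2$, with compact limits. Along any convergent subsequence $P_T$ has the same limit. The nonzero eigenvalues of compact operators are continuous in norm, so $e^{-Tr_j(L)}-e^{-Tr_j(L_0)}\to0$.

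Every chain satisfies $d(t)\ge\frac12e^{-r_1t}$. Parts (d) and (e) of Proposition~\ref{pr:tasep} thus give $c\le Tr_1(L_0)\le C$. This yields the rest of (c) and the lower bound in (a).
\end{proof}

\section{Explicit formulas}\label{se:explicit}
It remains to prove parts (a)--(d) of Proposition~\ref{pr:tasep}. Exchanging particles with holes and reflecting, we may assume that $\rho\le1/2$.

Give the particle at $y\in\Z$ the label $-h(y)$. A height function then becomes an increasing sequence $Y=(y_j)_{j\in\Z}$ of positions, with $y_{j+k}=y_j+N$. Put
\[
a(Y)=\min_j(\rho y_j-j)=\min\tilde h,\qquad b(Y)=\max_j(\rho y_j-j)=\max\tilde h-\rb .
\]

\subsection{The roots}
Let $\ell(w)=\rb+\rho w$ and $u=\rb/\ell(w)$. For $z\ne0,1$, a \emph{root} is one of the $N$ distinct solutions of $w^k=z\ell(w)^N$. At a root,
\[
u^Nw^k=\kappa:=\rb^Nz,\qquad p(u):=u^{N-k}(1-u)^k=\zeta:=\rho^k\rb^{N-k}z .
\]
Baik and Liu \cite[Proposition 5.1]{BL} proved, in the variable $u-1$, that
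\begin{equation}\label{eq:BL}
P^0_t(Y,X)=\oint\frac{dz}{2\pi\mathrm iz}\det\Bigl[\sum_{\text{roots}}u^{y_j-x_i}w^{j-i}e^{t(u-1)}\omega(u)\Bigr]_{i,j=1}^k ,
\end{equation}
where $\omega(u)=\frac{u-1}{N(u-\rb)}=\frac{p(u)}{up'(u)}$ and the contour surrounds $0$. We take $|z|=z_0$, a small constant. Then $|\zeta|\asymp N^{-1/2}|\Omega|^{-1}$.

By Rouch\'e's theorem, the set $\cR$ of \emph{inner} roots, those with $|w|<1$, is mapped bijectively onto the $k$th roots of $z$ by $w\mapsto w\ell(w)^{-1/\rho}$. The other roots have $|w|>1$, and we call them \emph{outer}. If $f$ is analytic in the unit disc and $f(0)=0$, the argument principle gives
\[
\sum_{\cR}f(w)=\sum_{n\ge1}\frac{z^n}n[w^{nk-1}]f'(w)\ell(w)^{nN}.
\]
Put $\beta_n(r)=\mathbb P(\mathrm{Bin}(nN,\rho)=nk+r)$ and $\Gamma(z)=\sum_n\beta_n(0)z^n/n$, so that $\Gamma=O(N^{-1/2})$. As in \cite{DL}, we obtain
\begin{equation}\label{eq:sums}
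\sum_\cR\log u=-\rho\Gamma,\qquad
\sum_\cR(1-u)=\chi\Gamma+\frac\chi N\int_0^1\Gamma(sz)s^{-1-1/N}ds .
\end{equation}
The last term is $O(1/T)$. Likewise $\sum_\cR w^r=r\sum_n\beta_n(-r)z^n/n$, and the sum of $w^{-r}$ over the outer roots is $r\sum_n\beta_n(r)z^n/n$. Since $\sum_{r\ge1}r\beta_n(-r)\beta_{n'}(r)\le C\sqrt n$, expanding the logarithm gives
\begin{equation}\label{eq:cross}
\prod_{w\text{ inner},\ w'\text{ outer}}|1-w/w'|\asymp1 .
\end{equation}

For a root, put $\sigma=-\log|w|$ and $\xi=\sqrt N|\sigma|$. Then $|u|=\rb|z|^{1/N}e^{\rho\sigma}$ and $|1-u|=\rho|z|^{1/N}e^{-\rb\sigma}$, so $\sigma$ is bounded. Moreover, $\re u=\frac12(1+|u|^2-|1-u|^2)$ is a function $\Phi(\sigma)$ with
\begin{equation}\label{eq:Phi}
\Phi'(\sigma)=\chi|z|^{2/N}\bigl(\rb e^{2\rho\sigma}+\rho e^{-2\rb\sigma}\bigr).
\end{equation}
The bracket lies between $1+c\sigma^2$ and $1+C\sigma^2$. At a root we have $|u-\rb|^2=\Phi'(\sigma)-\chi$, and $\sigma$ is a smooth function of $u$ vanishing at $\rb$. It follows that $\xi\ge c$ and $|u-\rb|\asymp|\sigma|$.

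The function $N^{-1}\log(p(u)/p(\rb))$ has a double zero at $\rb$, and at roots it takes values in $(\log z+2\pi\mathrm i\Z)/N$. Hence
\begin{equation}\label{eq:count}
\text{at most $Cx^2$ roots have $\xi\le x$.}
\end{equation}

\subsection{The determinants}
For a set $\cA$ of $k$ roots, put
\[
D_Y(\cA)=\det[u^{y_j}w^j]_{1\le j\le k,\ w\in\cA}.
\]
Shifting the range of $j$ up by one multiplies this by $(-1)^{k-1}\kappa$. Let $\partial G(Y)$ be the sum, over all sets $J$ of particles on the ring that have a hole to their left, of $(-1)^{|J|}$ times the value of $G$ after these particles have stepped left. As functions of $Y$,
\begin{equation}\label{eq:eigen}
L_0D(\cA)=\sum_\cA(u-1)\cdot D(\cA),\qquad\partial D(\cA)=\prod_\cA(1-1/u)\cdot D(\cA).
\end{equation}
Both identities follow from multilinearity if no two particles are adjacent. If $y_{j+1}=y_j+1$, then $u-1$ times row $j$ is a constant multiple of row $j+1$. So the blocked moves contribute nothing.

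The next proof uses a random walk stopped at the height function, an idea from \cite{MQR} that was brought to the ring in \cite{BLL}. Write $\Upsilon=\prod_\cR|u|=e^{-\rho\re\Gamma}$, and let $\mathsf V$ be the modulus of the Vandermonde determinant of the inner values of $u$.

\begin{lemma}\label{lm:det}
Uniformly in $Y$,
\[
|D_Y(\cR)|\asymp|\kappa|\,(\rb/\rho)^{\binom k2}\,\mathsf V\,\Upsilon^{N-k}e^{-a(Y)\re\Gamma}.
\]
For real $z$, the ratios $D_Y(\cR)/D_{Y'}(\cR)$ are positive. If $|\cA\setminus\cR|=n$, then
\[
|D_Y(\cA)|\le n^{n/2}\exp\Bigl(-a(Y)\sum_{\cA\triangle\cR}|\sigma|\Bigr)|D_Y(\cR)| .
\]
\end{lemma}
\begin{proof}
Put $a=a(Y)$ and $m_w(x,j)=w^j\ell(w)^{-x}$. At a root,
\[
|m_w(x,j)|=|z|^{x/N}e^{\sigma(\rho x-j)},\qquad m_w(x+N,j+k)=z\,m_w(x,j).
\]
Consider the walk that steps by $(1,1)$ with probability $\rho$ and by $(1,0)$ otherwise. It makes $m_w$ a martingale. Started with $x\le y_j$, it stays in the region $O_Y=\{(x,j):x<y_j\}$ until it hits a point $(y_J,J)$, which happens almost surely. For inner $w$ the stopped martingale is bounded, so
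\begin{equation}\label{eq:stop}
m_w(x,j)=\mathbb E\,m_w(y_J,J).
\end{equation}
This extends to real $x\le y_j$. Indeed, with $\alpha=\lceil x\rceil-x$ we have $\ell^\alpha=\rb^\alpha(1-\rho w/\ell)^{-\alpha}$. So it suffices to start the walk at $(\lceil x\rceil+i,j+i)$, where $i$ is negative binomial.

Take $x=(j+a)/\rho$, and let $f_j(w)$ be the right side of \eqref{eq:stop}, now as a function on all roots. It is a linear combination of the $k$ rows $u^{y_i}w^i$. For inner $w$, the function $f^w=k^{-1}\sum_{j=1}^kf_j/f_j(w)$ equals $1$ at $w$ and vanishes at the other inner roots, by orthogonality of the $k$th roots of unity. At an outer root $w'$ we have $|f^w(w')|\le e^{(\sigma'-\sigma)a}$, because $y_J\ge x$ and $\rho y_J-J\ge a$. Thus $D_Y(\cR)\ne0$, and $D_Y(\cA)/D_Y(\cR)$ is, up to sign, an $n\times n$ minor of $(f^w(w'))$. Hadamard's inequality gives the last statement.

By \eqref{eq:stop}, moving particle $j$ one step left into a hole multiplies $D_Y(\cR)$ by $1+\sum_{n\ge1}c_nz^n$. Here $c_n$ is the probability that the walk goes from $(y_j-1,j)$ to $(y_j-1+nN,j+nk)$ inside $O_Y$. For real $z$ this factor is positive.

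Suppose that $a$ is attained at the label $i$. Let $Y^\circ\ge Y$ be the state in which the particles $i-k+1,\dots,i$ form a block ending at $y_i$, and pass from $Y^\circ$ to $Y$ by single steps. Extend each walk counted by one of the $c_n$ periodically. The extension determines the step, since that is the step at which it stops fitting inside the region. It has $\rho x-j<a$ at $x=y_i$, and $\rho x-j\ge a$ somewhere. So the sum of $c_n$ over all steps is at most $\beta_n(0)$ times the expected maximum of a centred bridge of length $nN$. This is at most $C$. For small $z_0$ we conclude that $|D_Y(\cR)|\asymp|D_{Y^\circ}(\cR)|$.

Finally, $D_{Y^\circ}$ is a Vandermonde determinant in $uw=\rb(1-u)/\rho$. Using $\prod_\cR|uw|=|\kappa|\Upsilon^{-\rb/\rho}$, we find
\[
|D_{Y^\circ}(\cR)|=|\kappa|\,(\rb/\rho)^{\binom k2}\,\mathsf V\,\Upsilon^{(a+(k-1)\rb)/\rho}.
\]
Since $\Upsilon\asymp1$, this is the first statement.
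\end{proof}

\begin{lemma}\label{lm:kernel}
Let $t=sT$ with $0<s\le1$, and put $H=(b(X)-a(Y)-\chi t)/\sqrt N$. Then
\[
P^0_t(Y,X)\le N^{-1/2}|\Omega|^{-1}\exp\bigl(C|H|+C(1+H_+)^{5/2}s^{-3/2}\bigr).
\]
\end{lemma}
\begin{proof}
Put $x^*_j=-x_{-j}$, so that $a(X^*)=-b(X)$. By the Cauchy--Binet formula, the determinant in \eqref{eq:BL} is the sum over $\cA$ of
\[
\tau_\cA=\pm\kappa^{-k-1}D_Y(\cA)D_{X^*}(\cA)\prod_\cA e^{t(u-1)}\omega(u).
\]
We have $\prod_\cR|p'(u)|=\mathsf V^2\prod|u-u'|$, where $u$ is inner and $u'$ is outer. Also $u-u'=u(1-u')(1-w/w')$. The product of $|1-u|$ over all roots is $|\zeta|$, so the product of $|1-u'|^k$ over the outer roots is $\Upsilon^{N-k}$. By \eqref{eq:cross}, then,
\[
\prod_\cR|\omega|\asymp|\zeta|^k\,\mathsf V^{-2}\,\Upsilon^{-2(N-k)}.
\]
Lemma~\ref{lm:det} and \eqref{eq:sums} now give $|\tau_\cR|\asymp|\zeta|\exp(H\sqrt N\re\Gamma)\le|\zeta|e^{C|H|}$.

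For a general $\cA$ we use Lemma~\ref{lm:det} on the determinants and \eqref{eq:Phi} on the exponentials. The ratios of the $\omega$'s are at most $C\xi$, and $n^n\le\prod_{\cA\triangle\cR}C\xi$ by \eqref{eq:count}. Hence
\begin{equation}\label{eq:terms}
|\tau_\cA|\le C|\zeta|e^{C|H|}\prod_{\cA\triangle\cR}\exp\bigl(C(1+H_+)\xi-cs\xi^3\bigr).
\end{equation}
Let $x$ be a large multiple of $\sqrt{(1+H_+)/s}$. At most $Cx^2$ roots have $\xi\le x$, and each of them has a factor at most $e^{C(1+H_+)x}$. The other factors are at most $e^{-\xi}$, and their sum is bounded. Summing over all subsets of the roots finishes the proof.
\end{proof}

\subsection{Large currents}
The last bound is poor for large $H$, so we must show that large $H$ is correspondingly unlikely. We adapt the construction of disjoint paths in \cite{BGHH}.

We use the following estimate for independent exponential weights of mean one on $\Z^2$ \cite[Theorems 4.1 and 4.2(iii)]{BGZ}. Suppose that $\alpha/\beta$ lies in a fixed compact subset of $(0,\infty)$ and that $r=\alpha+\beta$ is large. Consider the up-right paths from $0$ to $(\alpha,\beta)$ that stay within $Cr^{2/3}$ of the straight segment. With probability at least $1-Ce^{-cx}$, one of them has weight at least $(\sqrt\alpha+\sqrt\beta)^2-xr^{1/3}$, not counting its last point.

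\begin{lemma}\label{lm:tail}
Let $\Lambda\le N^{1/9}$ be a large integer and let $t=T/\Lambda$. For every initial state and every site $x$,
\[
\mathbb P\bigl(\tilde h_t(x)>\min\tilde h_0+\chi t+C\Lambda^3\sqrt N\bigr)\le e^{-c\Lambda^9}.
\]
\end{lemma}
\begin{proof}
Represent the jump of particle $j$ out of site $x$ by the point $(x-j,-j)$. It is made an exponential time after its left and lower neighbours have both been made. These times are independent, apart from the period $(N-k,-k)$.

Move the origin to the next jump of a particle attaining $a(Y)$, and write points as $\tau(\rb^2,\rho^2)+y(\rb,-\rho)$. The period becomes $(\tau,y)=(0,N)$, and $\rho x-j=a(Y)+\chi\tau$. For $|y|\le c\tau$, the quantity $(\sqrt\alpha+\sqrt\beta)^2$ is at least $\tau-Cy^2/\tau$. No jump is made before the weight of any path leading to it from the origin. So it suffices to find, with probability $1-e^{-c\Lambda^9}$, a path of weight at least $r-C\Lambda^3\sqrt N$ to a given point $(r,y^*)$ with $t\le r\le2t$ and $0\le y^*<N$.

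Put $n=\Lambda^5$, let $C_1$ be large, and consider the curves
\[
y_l(\tau)=\frac{y^*\tau}r+C_1l\Bigl(\frac{\min(\tau,r-\tau)}n\Bigr)^{2/3},\qquad1\le l\le l_0=\lfloor c\Lambda^4\rfloor .
\]
For small $c$ they lie in a strip of width $N/2$. Their slopes are $O(1/\Lambda)$ on $[n,r-n]$, and $\int(y_l')^2\le C\Lambda\sqrt N$.

For $i\ge1$, cut $[2^{-i-1}r,2^{-i}r]$ and its mirror image into $n$ pieces each, of length $r_i=2^{-i-1}r/n$. Continue as long as $r_i$ exceeds a large constant. On each curve, round the division points to the lattice and join them by best restricted paths as above. Complete the two ends arbitrarily, at a loss of $O(n)$. Neighbouring curves are at least $C_1r_i^{2/3}$ apart at level $i$, so all pieces use independent weights.

A piece at level $i$ loses $r_i^{1/3}Z$, where $\mathbb Ee^{\lambda Z_+}\le e^{C\lambda}$ for small $\lambda>0$. By Chernoff's bound, the sum of $2^{-i/3}Z_+$ over all pieces is at most $Cl_0n$ with probability at least $1-e^{-l_0n}$. On this event, the pieces of some curve lose at most $Cn(r/n)^{1/3}\le C\Lambda^3\sqrt N$ in total.
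\end{proof}

\subsection{Proof of Proposition~\ref{pr:tasep}}
(a) For $z=\pm z_0$, the function $|D_Y(\cR)|$ is an eigenfunction of $L_0$, by Lemma~\ref{lm:det} and \eqref{eq:eigen}. Since $\pm\Gamma(\pm z_0)\asymp N^{-1/2}$, that lemma and \eqref{eq:sums} give
\begin{equation}\label{eq:moment}
\mathbb E\exp\bigl(cN^{-1/2}|a(Y_t)-a(Y_0)-\chi t|\bigr)\le C\qquad(t\le T)
\end{equation}
from every initial state. In stationarity, $N^{-1/2}\osc\tilde h$ is tight at both times.

(b) Put $\Lambda=M^5$, and run the TASEP from $\mu$ for $M^2$ steps of length $T/\Lambda$. Call a step \emph{good} if $-\Lambda^9\le H\le C\Lambda^3$. By Lemma~\ref{lm:kernel}, the good part of the transition matrix on $\Omega$ has entries at most $e^{C\Lambda^9}/|\Omega|$. So the probability of having a good step and ending in $A$ is at most $e^{CM^{45}}\pi(A)$.

Cover the ring by at most $\Lambda^{10}$ intervals of length $\lceil N/\Lambda^{10}\rceil$. Call a state \emph{rough} if $\tilde h$ oscillates by more than $\sqrt N$ on one of them. By Hoeffding's inequality the rough states have $\pi$-measure at most $e^{-cM^{50}}$. So some step ends in a rough state with probability at most $M^2e^{M^{47}-cM^{50}}$.

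Apply \eqref{eq:moment}, and apply Lemma~\ref{lm:tail} at one site of each interval. From any state, a step that is not good and does not end in a rough state has probability at most $e^{-cM^{45}}$. All $M^2$ steps are of this kind with probability at most $e^{-cM^{47}}$.

(c) Lift each state to the $Y$ with $0\le a(Y)<1$, and write $P^0_tg(Y)=\sum_XP^0_t(Y,X)g(X)$. By (a) we may restrict the sum to $|b(X)-\chi t|\le K\sqrt N$, at a small cost in $L^2(\pi)$. This leaves $O(\sqrt N|\Omega|)$ terms. By \eqref{eq:terms}, at a uniformly small cost we may keep only the boundedly many $\cA$ that have $\xi\le K'$ on $\cA\triangle\cR$. Constants may now depend on $K$ and $K'$.

For these $\cA$ we have $|D_Z(\cA)|\le C\mathcal N\exp(C|a(Z)|/\sqrt N)$ for all $Z$, where $\mathcal N$ is the value of $|D_Y(\cR)|$ at some fixed lift. Also $\prod_\cA|1-1/u|\le C|\zeta|$. It suffices to prove that
\[
|D_{Y'}(\cA)-D_Y(\cA)|\le C\mathcal N\,d/\sqrt N
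\]
when the height functions are at distance $d\le\sqrt N$ and $|a(Y)|\le2\sqrt N$. Passing through $Y\wedge Y'$, we may assume that $Y\le Y'$. M\"obius inversion in the distributive lattice $\X$ gives
\[
D_{Y'}(\cA)-D_Y(\cA)=\sum_{Z\le Y',\ Z\not\le Y}\partial D_Z(\cA).
\]
Each state of $\Omega$ has at most $d$ lifts $Z$ in this sum, and they satisfy $|a(Z)|\le b(Z)-a(Z)+C\sqrt N$. Under $\pi$, the variable $(b-a)/\sqrt N$ has Gaussian tails. So by \eqref{eq:eigen} the sum is at most $C\mathcal N|\zeta||\Omega|d$, as required.

(d) We construct a Bethe eigenfunction in the manner of \cite{GS}. Let $z$ range over a fixed compact subinterval of $(-\infty,0)$. The function $\Theta$ from Section~\ref{se:queues} satisfies $\Theta(\theta)=e^{-\chi N\theta^2/2}+o(1)$ uniformly. So no root crosses the unit circle as we move from $0$ to $z$. Thus \eqref{eq:sums} and the identity $\prod_\cR w=(-1)^{k-1}\kappa e^\Gamma$ continue analytically, with
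\[
\Gamma(z)=-\frac1{2\pi}\int_{-\pi}^\pi\log(1-z\Theta(\theta))\,d\theta .
\]

In the variable $y=-\sqrt{\chi N}\log w$, the root equation tends to $e^{-y^2/2}=z$. Put $y(z)=\sqrt{2\pi\mathrm i-2\log|z|}$, with positive real part. By Hurwitz's theorem there are an inner root $w$ and an outer root $w'$, continuous in $z$, whose values of $y$ tend to $\pm y(z)$. Obtain $\cA$ from $\cR$ by replacing $w,\bar w$ with $w',\bar w'$.

Raising the height function by one multiplies $D(\cA)$ by $(-1)^{k-1}\kappa/\prod_\cA w=e^{-\Gamma_1}$, where $\Gamma_1=\Gamma+2\sigma-2\sigma'$. We have
\[
\sqrt{\chi N}\,\Gamma_1(z)\to4\re y(z)-\frac1{2\pi}\int_{\mathbb R}\log\bigl(1+|z|e^{-x^2/2}\bigr)dx .
\]
The limit is positive near $0$ and negative near $-\infty$. So if the interval is large enough, $\Gamma_1$ vanishes at some $z$ in it. For this $z$, the determinant $D(\cA)$ is a function on $\Omega$. It is nonzero at block states, and it is not constant because $\partial$ kills constants. By \eqref{eq:sums}, \eqref{eq:Phi} and \eqref{eq:eigen}, its eigenvalue is $-\chi\Gamma_1+O(1/T)=O(1/T)$. \qed

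\section{Open questions and a conjecture}\label{se:open}
The Bethe ansatz calculations \cite{GS,GM} give $r_1(L_0)\sim2\sqrt\chi\cdot6.509\ldots\cdot N^{-3/2}$. We have neither used nor proved this value. Theorem~\ref{th:main} shows that the constant, multiplied by $m$, is the same for every driven gas.

Our gases all have the mean current $m\rho(1-\rho)$. A general current that is strictly concave in $\rho$ should lead to the same relaxation, but \eqref{eq:sector} is then unavailable. It would also be interesting to treat several types of particles, as in \cite{AS}, together with longer jumps. There the stationary distribution itself is unknown.

Finally, part (a) of the theorem concerns all initial states, but the total variation statement in part (b) concerns only typical ones. We do not control the height profile during the short initial period in which Lemma~\ref{lm:first} does its work, and we expect that nothing unusual happens there.

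\begin{conj}
For every driven gas and every $s>0$,
\[
\max_\eta\|e^{sTL}(\eta,\cdot)-e^{msTL_0}(\eta,\cdot)\|_\TV\to0 .
\]
In particular, $d_L(sT)-d_{L_0}(msT)\to0$.
\end{conj}

\end{document}
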